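\documentclass[11pt,letterpaper]{amsart}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\defeq}{\coloneqq}
\newcommand{\N}{\mathbb N}
\newcommand{\hh}{{\mathbf H^2}}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathrm{m}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Smooth harmonic maps from finite covers into round spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

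\begin{document}

\begin{abstract}
We prove that a closed Riemannian manifold of any dimension, provided it has finite covers of arbitrarily large degree, has a finite cover carrying a smooth nonconstant harmonic map into a round sphere. The same construction answers a question of A.~Song: it realizes every Hurwitz surface of large systole as an almost hyperbolic minimal surface in a sphere, with no random choice and no spectral gap.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of James Eells and Joseph Sampson \cite{ES}, any map from a closed Riemannian manifold to a closed manifold of nonpositive curvature can be deformed to a smooth harmonic map. For round spheres, a much weaker existence question remains, to our knowledge, open: does every closed Riemannian manifold carry a smooth nonconstant harmonic map into some sphere?

When the first Betti number is positive, Hodge theory gives a map to the circle. Mikhail Karpukhin and Daniel Stern \cite{KS} constructed nonconstant harmonic maps into spheres of large dimension which are smooth outside a set of codimension at least $7$, so the answer is positive up to dimension $6$. In higher dimensions, Denis Vinokurov \cite{Vin} showed that the harmonic maps obtained by maximizing eigenvalues can indeed be singular. We solve the problem up to a finite cover, in all dimensions, for every manifold which has enough covers.

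\begin{corA}
Let $M$ be a closed connected Riemannian manifold having connected finite covers of arbitrarily large degree. Then some finite cover of $M$ admits a smooth nonconstant harmonic map into a round sphere.
\end{corA}

The hypothesis holds as soon as $\pi_1(M)$ has an infinite linear quotient. This includes closed quotients of irreducible symmetric spaces of noncompact type and higher rank, endowed with an arbitrary metric, for which all finite covers have zero first Betti number. Our method says nothing about simply connected manifolds.

Our second application concerns surfaces. Robert Bryant \cite{Bry} proved that a minimal surface in a round sphere never has constant negative curvature. Antoine Song \cite{Song} found branched minimal surfaces whose curvature is close to $-8$ on average. Michele Ancona, Fran\c cois Labourie, Anna Roig-Sanchis and J\'er\'emy Toulisse \cite{ALRT} then found immersed ones whose curvature is uniformly close to $-8$. Both constructions start from strongly convergent unitary representations, which are produced by probabilistic methods, and Song asks in the introduction of \cite{Song} for an explicit construction of almost hyperbolic minimal surfaces. The negatively curved surfaces of Riccardo Caniato \cite{Can} are deterministic, but their curvature is far from constant. We show that very classical Riemann surfaces already do the job.

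\begin{corB}
Let $\Gamma$ be a cocompact triangle group in $\mathrm{PSL}(2,\mathbb R)$. There are constants $\ell_0$ and $(c_s)_{s\in\N}$ with the following property. Let $\Gamma'$ be a torsion free normal subgroup of finite index, and assume that $\Sigma=\Gamma'\backslash\hh$ has systole $\ell\geq\ell_0$. Then $\Sigma$ admits a conformal minimal immersion into a unit sphere, equivariant under an orthogonal representation of $\Gamma/\Gamma'$, whose curvature $\kappa$ satisfies for all $s$
\[\Vert\kappa+8\Vert_{C^s}\leq c_s\,\ell^{-1/4}~.\]
\end{corB}

For instance, this applies to all but finitely many of the Hurwitz surfaces with automorphism group $\mathrm{PSL}(2,\mathbb F_p)$ found by Murray Macbeath \cite{Mac}, since their systoles tend to infinity \cite{KSV}. The recipe is as follows. Set $k=\lceil[\Gamma:\Gamma']\exp(-\ell^{1/3})\rceil$. Among invariant functions $V:\Sigma\to[0,1]$, take any one which maximizes the sum of the mean of $V$ and the $k$-th eigenvalue of $-\Delta-V$. The coordinates of the immersion are then eigenfunctions for that eigenvalue. Thus the Riemann surface and the variational problem are explicit, although we do not obtain a closed formula for the map.

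Both corollaries come from a single statement. Let $X$ be a connected noncompact Riemannian manifold and $\Gamma$ a discrete group of isometries acting cocompactly on $X$, possibly with torsion. A sequence $(\Gamma_j)_{j\in\N}$ of finite index normal subgroups is \emph{residual} if every nontrivial element of $\Gamma$ belongs to only finitely many of them.

\begin{maintheorem}
There is a smooth nonnegative $\Gamma$-invariant function $V_\infty$ on $X$ such that the following holds for every residual sequence $(\Gamma_j)_{j\in\N}$. For $j$ large enough, there exists a smooth nonconstant harmonic map $u_j$ from $\Gamma_j\backslash X$ to a finite dimensional unit sphere, equivariant under an orthogonal representation of $\Gamma/\Gamma_j$, and
\[\lim_{j\to\infty}\vert\d u_j\vert^2=V_\infty\]
in the $C^\infty$ topology. If $X$ is homogeneous, $V_\infty$ is the constant $\lambda_0(X)$, the bottom of the spectrum of $X$.
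\end{maintheorem}

The closest earlier result is the convergence theorem of Song \cite[Theorem 0.4]{Song}, which deals with surfaces and with energy minimizers. There, strong convergence rules out small eigenvalues. It has now been established for further groups \cite{GKMP}, but it fails for a general residual sequence.

Let us explain how we avoid it. A large cover may have many small eigenvalues, but their number is negligible compared with its degree. We skip them, and maximize an eigenvalue whose index is large but still negligible. As in the work of Alexander Grigor'yan, Nikolai Nadirashvili and Yannick Sire \cite{GNS}, we restrict to potentials lying between two fixed bounds. A maximizer yields a smooth harmonic map as soon as these bounds play no role, and we check this by comparison with a limit problem on $X$. The limit problem involves only positive solutions. This confines the corresponding map locally to a hemisphere, which prevents singularities in every dimension.

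\section{Harmonic maps and Schr\"odinger operators}

\subsection{Periodic potentials}

We fix $X$ and $\Gamma$ as above, as well as a relatively compact measurable fundamental domain $D$. Our sign convention is $\Delta=\operatorname{div}\nabla$. A $\Gamma$-invariant function $h$ is called \emph{periodic}, and $\m(h)$ denotes its mean on $D$. A \emph{potential} is a bounded measurable periodic function. For a potential $W$ and $\phi$ in $H^1(X)$, we set
\[e(\phi)\defeq\sum_{\gamma\in\Gamma}\phi^2\circ\gamma~,\qquad
Q_W(\phi)\defeq\int_X\big(\vert\d\phi\vert^2-W\phi^2\big)=\int_X\vert\d\phi\vert^2-\int_DW\,e(\phi)~.\]

\begin{definition}
A potential $W$ is \emph{admissible} if $Q_W$ is nonnegative on $H^1(X)$, or equivalently on $C^\infty_c(X)$.
\end{definition}

Fix $\phi_0$ in $C_c^\infty(X)$ with $e(\phi_0)=1$, and let $E_0=\int_X\vert\d\phi_0\vert^2$. Then
\begin{equation}\label{eq:E0}
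Q_W(\phi_0)\geq0\quad\Longrightarrow\quad\int_DW\leq E_0~.
\end{equation}
Integrating by parts against $\phi_0^2$ also shows that the Laplacian of a periodic function has zero mean.

We will use the maximum principle in the following form.

\begin{lemma}\label{lem:max}
Let $h$ be a continuous periodic function whose distributional Laplacian is bounded. If $\Delta h<0$ almost everywhere on $\{h<1\}$, then $h\geq1$. If $\Delta h>0$ almost everywhere on $\{h>1\}$, then $h\leq1$.
\end{lemma}

\begin{proof}
By cocompactness, $h$ attains its minimum. If this minimum were less than $1$, the strong maximum principle would make $h$ constant near a minimum point, contradicting $\Delta h<0$. The second statement follows by considering $2-h$.
\end{proof}

\subsection{Vector valued solutions}

Let $\cH$ be a real separable Hilbert space, possibly of finite dimension, and $W$ a potential. A continuous map $u:X\to\cH$ is a \emph{$W$-solution} if, for all $a$ in $\cH$, the function $v=\langle u,a\rangle$ satisfies $\Delta v+Wv=0$ in the sense of distributions. Recall that a smooth map $u$ into a unit sphere is harmonic if and only if $\Delta u+\vert\d u\vert^2u=0$. The point of the next lemma is that its constants do not depend on $\cH$.

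\begin{lemma}\label{lem:est}
There are positive constants $r_0$ and $c$, depending only on $X$, such that every $W$-solution $u$ has the following properties.
\begin{enumerate}
\item\label{it:C1} The map $u$ is of class $C^{1,1/2}$. If $r\leq r_0$ and $r^2\Vert W\Vert_\infty\leq1$, then for concentric balls $B_r$ and $B_{2r}$,
\[\sup_{B_r}\big(\vert u\vert+r\vert\d u\vert\big)+r^{3/2}[\d u]_{C^{1/2}(B_r)}\leq c\Big(\frac1{\vol B_{2r}}\int_{B_{2r}}\vert u\vert^2\Big)^{1/2}~.\]
\item In the sense of distributions,
\begin{equation}\label{eq:norm}
\tfrac12\Delta\vert u\vert^2=\vert\d u\vert^2-W\vert u\vert^2~.
\end{equation}
\item\label{it:smooth} If $\vert u\vert=1$, then $W=\vert\d u\vert^2$ and $u$ is a smooth harmonic map. Each of its $C^s$ norms is bounded in terms of $X$, $s$ and $\Vert W\Vert_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For scalar solutions, the first item is the combination of local boundedness and interior $W^{2,p}$ estimates \cite[Theorems 8.17 and 9.11]{GT}. We apply it to $\langle u,a\rangle$ and take the supremum over unit vectors $a$. Summing the scalar version of \eqref{eq:norm} over an orthonormal basis gives the second item.

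If $\vert u\vert=1$, then \eqref{eq:norm} reads $W=\vert\d u\vert^2$. A $C^{s,1/2}$ bound on $u$ therefore gives a $C^{s-1,1/2}$ bound on $W$. Schauder estimates for the functions $\langle u,a\rangle$ turn it into a $C^{s+1,1/2}$ bound on $u$, and we conclude by induction.
\end{proof}

\subsection{A minimax theorem}

We need the following case of a result of Ky Fan \cite[Theorem 2]{Fan}.

\begin{theorem}[\sc Fan]\label{thm:Fan}
Let $\mathcal A$ be a compact convex subset of a Hausdorff topological vector space, $\mathcal B$ a nonempty set, and $L:\mathcal A\times\mathcal B\to\mathbb R$ a function which is continuous and affine in the first variable. Assume that for all $b'$ and $b''$ in $\mathcal B$ and all $t$ in $[0,1]$, there is $b$ in $\mathcal B$ with $L(\cdot,b)\leq tL(\cdot,b')+(1-t)L(\cdot,b'')$. Then
\[\max_{\mathcal A}\,\inf_{\mathcal B}L=\inf_{\mathcal B}\,\max_{\mathcal A}L~.\]
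\end{theorem}

\section{The extremal potential}

This section is devoted to the limit problem, which defines $V_\infty$.

\begin{theorem}[\sc Existence and regularity of the extremal potential]\label{thm:extremal}
Among admissible potentials, there is a unique one, denoted by $V_\infty$, whose mean is maximal. It is smooth and nonnegative.
\end{theorem}

We first solve the problem among potentials bounded by a constant $C$. We then show that the bound is irrelevant when $C$ is large. The proof is completed in Section \ref{sec:proofextremal}.

\subsection{Limits of almost ground states}

The bottom of the spectrum on $X$ is usually not an eigenvalue. As a substitute, following G\'erard Besson, Gilles Courtois and Sylvestre Gallot \cite{BCG} and Song \cite{Song}, we view a function on $X$ as an equivariant map to $\ell^2(\Gamma)$ and take limits of such maps.

\begin{lemma}\label{lem:limit}
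Let $W$ be admissible. Let $(\phi_i)_{i\geq1}$ be a bounded sequence of nonnegative functions in $H^1(X)$ with $Q_W(\phi_i)\to0$. After extracting a subsequence, there is a $W$-solution $u$ such that $e(\phi_i)\to\vert u\vert^2$ in $L^1(D)$ and, for all $x$ and $y$ in $X$ and $\gamma$ in $\Gamma$,
\begin{equation}\label{eq:pos}
\langle u(\gamma x),u(\gamma y)\rangle=\langle u(x),u(y)\rangle\geq0~.
\end{equation}
\end{lemma}

\begin{proof}
The operator $H=-\Delta-W$ is self-adjoint and nonnegative on $L^2(X)$, and its heat semigroup preserves positivity. Let $\psi_i=\exp(-H)\phi_i\geq0$. By the spectral theorem, $\psi_i-\phi_i\to0$ and $H^l\psi_i\to0$ in $L^2(X)$ for every $l\geq1$. In particular $e(\psi_i)-e(\phi_i)\to0$ in $L^1(D)$.

Let $B\Subset B'$ be balls. Iterating the interior $W^{2,p}$ estimates and the Sobolev embedding, we find an integer $l_0$ and a constant $c$ such that
\[\Vert f\Vert_{C^1(B)}^2\leq c\sum_{l=0}^{l_0}\Vert H^lf\Vert_{L^2(B')}^2~.\]
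We apply this to $f=\psi_i\circ\gamma$ and sum over $\gamma$. As the translates of $B'$ have bounded overlap, the maps
\[u_i:X\to\ell^2(\Gamma)~,\qquad u_i(x)=\big(\psi_i(\gamma x)\big)_{\gamma\in\Gamma}~,\]
are bounded and Lipschitz on compact sets, uniformly in $i$.

Along a subsequence, the kernels $K_i(x,y)=\langle u_i(x),u_i(y)\rangle$ thus converge locally uniformly to a continuous kernel $K$. This kernel is of positive type, pointwise nonnegative, and invariant under the diagonal action of $\Gamma$. Moreover $K(x,x)=\lim e(\psi_i)(x)$. By the Cauchy--Schwarz inequality,
\[\Vert HK_i(x,\cdot)\Vert_{L^2(B)}\leq c\,\vert u_i(x)\vert\,\Vert H\psi_i\Vert_{L^2(X)}\longrightarrow0~,\]
so $HK(x,\cdot)=0$ for all $x$.

Being of positive type, $K$ can be written $K(x,y)=\langle u(x),u(y)\rangle$, where $u$ is a continuous map to a Hilbert space $\cH$ in which $u(X)$ has dense span. Since $u$ is bounded, each $\langle u,a\rangle$ is a uniform limit of linear combinations of the functions $K(x,\cdot)$. Hence $u$ is a $W$-solution.
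\end{proof}

Observe that, by \eqref{eq:pos}, the functions $\vert u\vert$ and $\vert\d u\vert$ are periodic.

\subsection{The truncated problem}

\begin{proposition}\label{prop:trunc}
For every $C\geq1$, there exist an admissible potential $W$, together with a sequence $(\phi_i)$ and a $W$-solution $u$ as in Lemma \ref{lem:limit}, such that
\[0\leq W\leq C~,\qquad\vert u\vert\leq1~,\qquad W=C\ \text{ on }\{\vert u\vert<1\}~.\]
Furthermore,
\begin{equation}\label{eq:bounds}
\int_D\vert\d u\vert^2\leq E_0~,\qquad\int_D\big(1-\vert u\vert^2\big)\leq\frac{E_0}C~.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of potentials with values in $[-1,C]$, with the weak-$*$ topology of $L^\infty(D)$. Let $\mathcal B$ be the set of nonnegative functions in $H^1(X)$, and
\[L(W,\phi)\defeq Q_W(\phi)+\int_DW=\int_X\vert\d\phi\vert^2+\int_DW\big(1-e(\phi)\big)~.\]
If $\phi^2=t\phi'^2+(1-t)\phi''^2$, then $\vert\d\phi\vert^2\leq t\vert\d\phi'\vert^2+(1-t)\vert\d\phi''\vert^2$, so Theorem \ref{thm:Fan} applies.

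On one hand, $\inf_{\mathcal B}L(W,\cdot)$ equals $\int_DW$ if $W$ is admissible, and $-\infty$ otherwise. On the other hand, $\max_{\mathcal A}L(\cdot,\phi)$ equals
\[J(\phi)\defeq\int_X\vert\d\phi\vert^2+\int_DP\big(1-e(\phi)\big)~,\qquad\text{where }P(t)=\max(Ct,-t)~.\]
Hence there is an admissible $W$ in $\mathcal A$ with $\int_DW=\inf J$.

Let $(\phi_i)$ be a minimizing sequence for $J$. It is bounded in $H^1(X)$, because $\int_X\phi_i^2=\int_De(\phi_i)\leq\vol D+J(\phi_i)$. We have
\[J(\phi_i)-\int_DW=Q_W(\phi_i)+\int_D\Big(P\big(1-e(\phi_i)\big)-W\cdot\big(1-e(\phi_i)\big)\Big)~.\]
The first term on the right and the integrand of the second are nonnegative, so both terms tend to $0$. Lemma \ref{lem:limit} then provides a $W$-solution $u$ with $P(1-\vert u\vert^2)=W\cdot(1-\vert u\vert^2)$ almost everywhere. In other words, $W=C$ on $\{\vert u\vert<1\}$ and $W=-1$ on $\{\vert u\vert>1\}$.

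By \eqref{eq:norm}, $\Delta\vert u\vert^2>0$ on $\{\vert u\vert>1\}$, so this set is empty by Lemma \ref{lem:max}. The function $\vert u\vert^2$ belongs to $W^{2,p}_{\mathrm{loc}}$, so its Laplacian vanishes almost everywhere on the level set $\{\vert u\vert=1\}$. On this set, \eqref{eq:norm} gives $W=\vert\d u\vert^2$. Therefore $W\geq0$ almost everywhere.

Finally, integrating \eqref{eq:norm} and using \eqref{eq:E0}, we get $\int_D\vert\d u\vert^2=\int_DW\vert u\vert^2\leq E_0$. The second bound in \eqref{eq:bounds} follows from $C(1-\vert u\vert^2)\leq W$.
\end{proof}

\subsection{Confinement to a hemisphere}

Harmonic maps with values in a compact subset of an open hemisphere are smooth, by a theorem of Stefan Hildebrandt, Helmut Kaul and Kjell-Ove Widman \cite{HKW}. We now show that the positivity in \eqref{eq:pos} places us in a similar situation, uniformly in $C$.

\begin{proposition}\label{prop:unit}
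If $C$ is large enough, the map $u$ of Proposition \ref{prop:trunc} satisfies $\vert u\vert=1$.
\end{proposition}

\begin{proof}
In this proof, all constants are independent of $C$. Let $\Omega$ be a ball containing the $2$-neighborhood of $D$.

\smallskip
\noindent\emph{Step 1: a coordinate of $u$ is bounded from below on $\Omega$.} Fix a coordinate cube $T$ in $\Omega$ which injects in $\Gamma\backslash X$, and divide it into equal cubes $T_\alpha$ of side $\delta$. Let $a_\alpha$ be the mean of $u$ on $T_\alpha$. The Poincar\'e inequality and \eqref{eq:bounds} give
\begin{align*}
\sum_\alpha\vol(T_\alpha)\vert a_\alpha\vert^2&=\int_T\vert u\vert^2-\sum_\alpha\int_{T_\alpha}\vert u-a_\alpha\vert^2\\
&\geq\vol(T)-\frac{E_0}C-c\,\delta^2E_0~.
\end{align*}
We fix $\delta$ so that the right-hand side is at least $\frac12\vol(T)$ for all large $C$. One of the means, say $a=a_\alpha$, then satisfies $\frac12\leq\vert a\vert^2\leq1$.

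Let $f=\langle u,a\rangle$. By \eqref{eq:pos} we have $0\leq f\leq1$, and so $\Delta f=-Wf\leq0$. Moreover, the mean of $f$ on $T_\alpha$ is $\vert a\vert^2\geq\frac12$. The weak Harnack inequality for nonnegative superharmonic functions \cite[Theorem 8.18]{GT}, applied along chains of balls, reads $\int_\Omega f\leq c\inf_\Omega f$. We obtain a positive constant $c_0$ such that
\begin{equation}\label{eq:hemi}
c_0\leq f\leq\vert u\vert\leq1\quad\text{on }\Omega~.
\end{equation}
By periodicity, $u$ vanishes nowhere. We write $u=\rho\,\omega$, with $\rho=\vert u\vert$.

\smallskip
\noindent\emph{Step 2: the direction $\omega$ is uniformly H\"older.} Since $u$ and $f$ solve the same linear equation, the quotient $w=u/f$ satisfies on $\Omega$
\[\operatorname{div}(f^2\nabla w)=f\Delta u-u\Delta f=0~.\]
The potential has disappeared from this equation. By \eqref{eq:hemi}, it is uniformly elliptic and $1\leq\vert w\vert\leq1/c_0$. We apply the De Giorgi--Nash estimate \cite[Theorem 8.24]{GT} to $\langle w,b\rangle$ for all unit vectors $b$. This bounds $w$ in $C^\beta$ on the $1$-neighborhood of $D$, for some fixed $\beta$ in $(0,1)$. The same then holds for $\omega=w/\vert w\vert$.

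\smallskip
\noindent\emph{Step 3: conclusion.} Let $r=C^{-1/2}$ and $x$ be a point of $D$. By item \eqref{it:C1} of Lemma \ref{lem:est} and \eqref{eq:hemi}, we have $[\d\omega]_{C^{1/2}}\leq c\,r^{-3/2}$ on the ball of radius $r$ about $x$. Taylor's formula and Step 2 give, for $0<t\leq r$,
\[\vert\d\omega(x)\vert\leq c\,\big(t^{\beta-1}+t^{1/2}r^{-3/2}\big)~.\]
Choosing $t=r^{1+\beta/2}$, we find $\vert\d\omega(x)\vert\leq c\,r^{\beta/4-1}$. As $\vert\d\omega\vert$ is periodic, it follows that, for $C$ large,
\[\vert\d\omega\vert^2\leq c\,C^{1-\beta/4}<C\quad\text{on }X~.\]
Since $\vert\d u\vert^2=\vert\d\rho\vert^2+\rho^2\vert\d\omega\vert^2$, equation \eqref{eq:norm} becomes
\[\Delta\rho=\big(\vert\d\omega\vert^2-W\big)\rho~.\]
The right-hand side is negative on $\{\rho<1\}$, where $W=C$. By Lemma \ref{lem:max}, $\rho=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:extremal}}\label{sec:proofextremal}

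Take $C$ as in Proposition \ref{prop:unit}, and let $W$, $(\phi_i)$ and $u$ be given by Proposition \ref{prop:trunc}. By item \eqref{it:smooth} of Lemma \ref{lem:est}, $W=\vert\d u\vert^2$ is smooth and nonnegative. Moreover $e(\phi_i)\to1$ in $L^1(D)$.

Let $W'$ be any admissible potential. Then
\[0\leq Q_{W'}(\phi_i)=Q_W(\phi_i)+\int_D(W-W')\,e(\phi_i)\longrightarrow\int_D(W-W')~,\]
so $\m(W')\leq\m(W)$.

Assume that equality holds, so that $Q_{W'}(\phi_i)\to0$ as well. Let $\psi$ be smooth and periodic. The sequence $(\psi\phi_i)$ is bounded in $H^1(X)$. By the Cauchy--Schwarz inequality for the nonnegative forms $Q_W$ and $Q_{W'}$,
\[\int_D(W-W')\,\psi\,e(\phi_i)=Q_{W'}(\phi_i,\psi\phi_i)-Q_W(\phi_i,\psi\phi_i)\longrightarrow0~.\]
Thus $\int_D(W-W')\psi=0$ for all such $\psi$, and $W'=W$. We set $V_\infty=W$.\qed

\subsection{The homogeneous case}

\begin{proposition}\label{prop:homog}
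If the isometry group $G$ of $X$ is transitive, then $V_\infty=\lambda_0(X)$.
\end{proposition}

\begin{proof}
The constant $\lambda_0(X)$ is admissible by definition. Let $W$ be admissible and $\phi$ be in $C^\infty_c(X)$. For every $g$ in $G$, the inequality $Q_W(\phi\circ g^{-1})\geq0$ reads
\[\int_XW(gx)\,\phi(x)^2\,\d x\leq\int_X\vert\d\phi\vert^2~.\]
Since $\Gamma$ is a cocompact lattice in $G$, we may average over $\Gamma\backslash G$ with respect to the invariant probability measure. This replaces $W(gx)$ by $\m(W)$. Hence $\m(W)\leq\lambda_0(X)$, and we conclude by the uniqueness in Theorem \ref{thm:extremal}.
\end{proof}

\section{Eigenvalues of finite covers}

Let $(\Gamma_j)_{j\in\N}$ be a residual sequence, $X_j=\Gamma_j\backslash X$ and $d_j=[\Gamma:\Gamma_j]$. Every compact subset of $X$ injects in $X_j$ for $j$ large, and $d_j\to\infty$. The elements of $\Gamma$ having a fixed point form finitely many conjugacy classes. After discarding finitely many terms, we may thus assume that each $\Gamma_j$ acts freely, so that $X_j$ is a closed connected manifold. For a potential $V$, we denote by
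\[\lambda^j_1(V)<\lambda_2^j(V)\leq\lambda_3^j(V)\leq\cdots\]
the eigenvalues of $-\Delta-V$ on $X_j$.

\subsection{Counting small eigenvalues}

\begin{lemma}\label{lem:many}
Let $\phi$ in $H^1(X)$ be supported in a compact set $S$ which injects in $X_j$. Let $N$ be the number of $\gamma$ in $\Gamma$ such that $\gamma S$ meets $S$. If $W$ is a potential with $\lambda_k^j(W)\geq0$ for some $k\leq d_j/N$, then $Q_W(\phi)\geq0$.
\end{lemma}

\begin{proof}
View $S$ as a subset of $X_j$. Each of its $d_j$ translates under $\Gamma/\Gamma_j$ meets at most $N$ of them, itself included. We can therefore select $k$ pairwise disjoint translates. If $Q_W(\phi)<0$, the corresponding translates of $\phi$ span a $k$-dimensional space on which the quadratic form of $-\Delta-W$ is negative definite. This gives $\lambda_k^j(W)<0$.
\end{proof}

The next lemma is a standard instance of the limit multiplicity principle of David DeGeorge and Nolan Wallach \cite{DW}, see also Harold Donnelly \cite{Don}.

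\begin{lemma}\label{lem:few}
For $\epsilon>0$, let $n_j(\epsilon)$ be the number of indices $k$ such that $\lambda^j_k(V_\infty)<-\epsilon$. Then $n_j(\epsilon)/d_j\to0$.
\end{lemma}

\begin{proof}
Let $p_t$ be the heat kernel of $-\Delta-V_\infty$ on $X$. Computing the trace of the heat semigroup on $X_j$, we get
\begin{equation}\label{eq:trace}
n_j(\epsilon)\exp(t\epsilon)\leq d_j\sum_{\gamma\in\Gamma_j}\int_Dp_t(x,\gamma x)\,\d x~.
\end{equation}
The kernel $p_t$ is positive. As $V_\infty$ is bounded, it satisfies a Gaussian upper bound for fixed $t$ \cite{CLY}. Since orbits grow at most exponentially, the same sum taken over all of $\Gamma$ converges. By dominated convergence, the sum in \eqref{eq:trace} therefore tends to $\int_Dp_t(x,x)\,\d x$ as $j\to\infty$.

This last quantity is nonincreasing in $t$, because $V_\infty$ is admissible. Hence $\limsup_j n_j(\epsilon)/d_j\leq c\exp(-t\epsilon)$ for all $t\geq1$, and we let $t$ go to infinity.
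\end{proof}

\begin{definition}
A sequence of integers $k_j\geq2$ is \emph{adapted} if
\[\lim_{j\to\infty}\frac{k_j}{d_j}=0\qquad\text{and}\qquad\liminf_{j\to\infty}\lambda^j_{k_j}(V_\infty)\geq0~.\]
\end{definition}

Adapted sequences exist by Lemma \ref{lem:few}: take $k_j=n_j(\epsilon_j)+2$, where $\epsilon_j$ tends to $0$ slowly enough.

\subsection{Maximizing an eigenvalue}

Fix $C>\max V_\infty$, and let $\mathcal V$ be the set of potentials with values in $[0,C]$. It is weak-$*$ compact and contains $V_\infty$. By the min-max formula, the functional
\[F^j_k(V)\defeq\lambda^j_k(V)+\m(V)\]
is an infimum of weak-$*$ continuous functions on $\mathcal V$. It therefore attains its maximum.

\begin{proposition}\label{prop:EL}
Let $k\geq2$, let $V$ maximize $F_k^j$ on $\mathcal V$, and let $\lambda=\lambda_k^j(V)$. There is a nonconstant map $u$ from $X_j$ to a Euclidean space, equivariant under an orthogonal representation of $\Gamma/\Gamma_j$, whose lift to $X$ is a $(V+\lambda)$-solution, and such that
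\[\m(\vert u\vert^2)=1~,\qquad V=C\ \text{ on }\{\vert u\vert<1\}~,\qquad V=0\ \text{ on }\{\vert u\vert>1\}~.\]
\end{proposition}

\begin{proof}
We also write $\m$ for the mean on $X_j$. Let $E$ be the eigenspace of $\lambda$, with the scalar product $\m(\phi\phi')$. The group $\Gamma/\Gamma_j$ acts orthogonally on $E$. For $x$ in $X_j$, let $\xi_x$ in $E$ represent the evaluation at $x$. Let $\mathcal B$ be the compact convex set of nonnegative symmetric endomorphisms of $E$ with trace $1$. For $A$ in $\mathcal B$, the function $e_A(x)=\langle A\xi_x,\xi_x\rangle$ has mean $1$. For $V'$ in $\mathcal V$, set
\[L(V',A)\defeq\m\big((V'-V)(1-e_A)\big)~.\]

We claim that $\min_{\mathcal B}L(V',\cdot)\leq0$ for every $V'$. Suppose not, and let $h=V'-V$. Testing with projections of rank one, we see that all the eigenvalues $\nu$ of the quadratic form $\phi\mapsto\m(h\phi^2)$ on $E$ are less than $\m(h)$. By first order perturbation theory, the eigenvalues of $-\Delta-V-th$ close to $\lambda$ are the numbers $\lambda-t\nu+o(t)$, and $\lambda^j_k(V+th)$ is one of them. Thus $F_k^j(V+th)>F_k^j(V)$ for small positive $t$, which contradicts maximality.

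By Theorem \ref{thm:Fan} and the compactness of $\mathcal B$, there is $A$ in $\mathcal B$ with $L(\cdot,A)\leq0$ on $\mathcal V$. As $V'-V$ is periodic, $L$ is unchanged when $A$ is conjugated by $\Gamma/\Gamma_j$. After averaging, we may assume that $A$ commutes with this group.

The map $u(x)=A^{1/2}\xi_x$ is then equivariant, its coordinates belong to $E$, and $\vert u\vert^2=e_A$. Let $V'$ be equal to $C$ on $\{\vert u\vert<1\}$ and to $0$ elsewhere. The function $(V'-V)(1-e_A)$ is nonnegative with nonpositive mean, hence vanishes almost everywhere. This gives the two conditions on $V$.

Finally, since $k\geq2$, the space $E$ is orthogonal to the positive first eigenfunction. It contains no nonzero constant, so $u$ is not constant.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Removing the constraints}

The Main Theorem is the combination of Theorem \ref{thm:extremal}, Proposition \ref{prop:homog} and the following more precise statement.

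\begin{theorem}\label{thm:precise}
Let $(k_j)_{j\in\N}$ be adapted. Let $V_j$ be any maximizer of $F^j_{k_j}$ on $\mathcal V$, let $\lambda_j=\lambda^j_{k_j}(V_j)$, and let $u_j$ be given by Proposition \ref{prop:EL}. For $j$ large enough, $u_j$ is a smooth harmonic map into the unit sphere and $\vert\d u_j\vert^2=V_j+\lambda_j$. These functions converge to $V_\infty$ in the $C^\infty$ topology.
\end{theorem}

\begin{proof}
It is enough to show that every subsequence has a further subsequence along which the conclusion holds, so we extract freely. Let $W_j=V_j+\lambda_j$, so that $\lambda^j_{k_j}(W_j)=0$.

\smallskip
\noindent\emph{Step 1: $W_j$ converges weakly to $V_\infty$.} Let $\phi$ be in $C^\infty_c(X)$. Since $k_j/d_j\to0$, Lemma \ref{lem:many} gives $Q_{W_j}(\phi)\geq0$ for $j$ large. For $\phi=\phi_0$, this and \eqref{eq:E0} yield $\lambda_j\leq E_0/\vol D$. We also have $\lambda_j\geq-C$. We may thus assume that $\lambda_j\to\lambda$ and that $W_j\to W$ in the weak-$*$ topology. The limit $W$ is admissible. By maximality,
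\[\m(W_j)=F^j_{k_j}(V_j)\geq F^j_{k_j}(V_\infty)=\lambda^j_{k_j}(V_\infty)+\m(V_\infty)~.\]
As $(k_j)$ is adapted, $\m(W)\geq\m(V_\infty)$. Theorem \ref{thm:extremal} then forces $W=V_\infty$.

\smallskip
\noindent\emph{Step 2: $\vert u_j\vert\to1$ and $\vert\d u_j\vert^2\to V_\infty$ uniformly.} The functions $e_j=\vert u_j\vert^2$ and $q_j=\vert\d u_j\vert^2$ are periodic, and $\m(e_j)=1$. By item \eqref{it:C1} of Lemma \ref{lem:est}, they are bounded in $C^{1/2}$. We may assume that they converge uniformly to functions $e$ and $q$.

If $e(x)<1$, then $W_j=\lambda_j+C$ on a fixed neighborhood of $x$ for $j$ large, and so $V_\infty(x)=\lambda+C$. Similarly, if $e(y)>1$ then $V_\infty(y)=\lambda$. These two cases cannot both occur, because $0\leq V_\infty<C$. Since $\m(e)=1$, it follows that $e=1$. Passing to the limit in the identity
\begin{equation}\label{eq:normj}
\tfrac12\Delta e_j=q_j-W_je_j
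\end{equation}
now gives $q=V_\infty$.

\smallskip
\noindent\emph{Step 3: $\vert u_j\vert=1$ for $j$ large.} The oscillation of $V_\infty$ is less than $C$, so at least one of the inequalities
\[\lambda+C>\max V_\infty~,\qquad\lambda<\min V_\infty\]
holds. In the first case, Step 2 and \eqref{eq:normj} show that, for $j$ large,
\[\tfrac12\Delta e_j=q_j-(\lambda_j+C)\,e_j<0\quad\text{on }\{e_j<1\}~.\]
Hence $e_j\geq1$ by Lemma \ref{lem:max}. In the second case, $\frac12\Delta e_j=q_j-\lambda_je_j>0$ on $\{e_j>1\}$ for $j$ large, hence $e_j\leq1$. In both cases $e_j=1$, since $\m(e_j)=1$.

By item \eqref{it:smooth} of Lemma \ref{lem:est}, $u_j$ is a smooth harmonic map, $W_j=q_j$, and $(q_j)$ is bounded in every $C^s$ norm. The uniform convergence of Step 2 is therefore smooth.
\end{proof}

\subsection{Proof of Corollary A}

Let $\Lambda$ be the intersection of all finite index subgroups of $\pi_1(M)$. Let $X$ be the corresponding Galois cover of $M$ and $\Gamma=\pi_1(M)/\Lambda$. By hypothesis $\Gamma$ is infinite, so $X$ is noncompact.

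Let $\Gamma_j$ be the intersection of the subgroups of $\Gamma$ of index at most $j$. It is normal, and it has finite index since $\Gamma$ is finitely generated. The sequence $(\Gamma_j)$ decreases to the trivial group, hence is residual. The Main Theorem gives the desired map on the finite cover $\Gamma_j\backslash X$ of $M$, for $j$ large.\qed

\subsection{Proof of Corollary B}

Here $X=\hh$, so $V_\infty=\frac14$ by Proposition \ref{prop:homog}, and we take $C=1$. Let $d=[\Gamma:\Gamma']$ and $k=\lceil d\exp(-\ell^{1/3})\rceil$. We drop the index $j$ from the notation, assume that $\ell$ is large, and denote by $c$ positive constants depending only on $\Gamma$. Since $\Sigma$ contains an embedded disc of radius $\ell/2$, we have $d\geq\exp(\ell/2)/c$. In particular $2\leq k\leq2d\exp(-\ell^{1/3})$.

\smallskip
\noindent\emph{The harmonic map.} By the estimates of Brian Davies and Nikolaos Mandouvalos \cite{DM}, the heat kernel of $-\Delta-\frac14$ satisfies, for $t\geq1$ and points at distance $r$,
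\[p_t(x,y)\leq c\,(1+r)\exp\Big(-\frac r2-\frac{r^2}{4t}\Big)~.\]
Take $t=\ell/4$. For $r\geq\ell$, the right-hand side is at most $c(1+r)\exp(-3r/2)$. A ball of radius $r$ contains at most $c\exp(r)$ points of a $\Gamma$-orbit, counted with multiplicity. The sum in \eqref{eq:trace} is thus at most $c$. With $\epsilon=8\ell^{-2/3}$, we get $n(\epsilon)\leq c\,d\exp(-2\ell^{1/3})<k$, that is,
\begin{equation}\label{eq:lower}
\lambda_k(V_\infty)\geq-8\,\ell^{-2/3}~.
\end{equation}

Any sequence of subgroups $\Gamma'$ with $\ell\to\infty$ is residual, and we have just shown that the corresponding integers $k$ are adapted. By Theorem \ref{thm:precise}, there is therefore $\ell_0$ such that, whenever $\ell\geq\ell_0$, any maximizer of $F_k$ yields an equivariant harmonic map $u$ from $\Sigma$ to a unit sphere. Its energy density $W=\vert\d u\vert^2$ lies between $\frac18$ and $1$, and so is bounded in each $C^s$ norm independently of $\Gamma'$. Moreover $\lambda_k(W)=0$. By maximality and \eqref{eq:lower}, we also have $\m(W)\geq\frac14-8\ell^{-2/3}$.

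\smallskip
\noindent\emph{Conformality.} We use the rigidity of compact triangle orbifolds as in \cite[Section 4]{ALRT}. The Hopf differential of $u$ is a $\Gamma$-invariant holomorphic quadratic differential. It descends to a meromorphic quadratic differential on $\Gamma\backslash\hh\simeq\mathbf P^1$ whose poles are simple and lie at the three cone points. Since $K_{\mathbf P^1}^2$ has degree $-4$, it vanishes.

Thus $u$ is harmonic and conformal, with induced metric $\frac W2\,\mathbf g_{\hh}$. As $W>0$, it is a minimal immersion, and its curvature is
\begin{equation}\label{eq:curv}
\kappa=-\frac{2+\Delta\log W}W~.
\end{equation}

\smallskip
\noindent\emph{The rate.} Let $R=\frac13\ell^{1/3}$. Let $\phi_y$ be the positive $L^2$-normalized first Dirichlet eigenfunction of the disc of radius $R$ about $y$, extended by zero. Its eigenvalue $\mu$ satisfies $\frac14\leq\mu\leq\frac14+4\pi^2/R^2$, by Shiu-Yuen Cheng \cite{Cheng}. The disc injects in $\Sigma$, and the integer $N$ of Lemma \ref{lem:many} is at most $c\exp(2R)$, so that $k\leq d/N$. Hence $Q_W(\psi\phi_y)\geq0$ for every smooth periodic function $\psi$.

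We integrate this inequality over $y$ in $D$. The integrand is invariant under the diagonal action of $\Gamma$ on the pair $(x,y)$, so we may instead integrate over $x$ in $D$ and $y$ in $\hh$. For all $x$, we have $\int\phi_y(x)^2\,\d y=1$ and $\int\vert\d\phi_y(x)\vert^2\,\d y=\mu$. Setting $h=W-\mu$, we obtain
\[\int_Dh\,\psi^2\leq\int_D\vert\d\psi\vert^2~,\qquad\text{while}\qquad\int_Dh\geq-c\,\ell^{-2/3}~.\]
Take $\psi=1\pm\ell^{-1/3}\zeta$, where $\zeta$ is smooth and periodic with $\int_D(\zeta^2+\vert\d\zeta\vert^2)\leq1$. This gives $\vert\int_Dh\,\zeta\vert\leq c\,\ell^{-1/3}$.

Now view $h$ as a function on a fixed closed surface which is a Galois cover of $\Gamma\backslash\hh$. We have shown that $\Vert h\Vert_{H^{-1}}\leq c\,\ell^{-1/3}$, and all the Sobolev norms of $h$ are bounded independently of $\Gamma'$. By interpolation, for every $s$ there is $s'$ such that
\[\Vert h\Vert_{C^s}\leq c_s'\,\Vert h\Vert_{H^{-1}}^{3/4}\,\Vert h\Vert_{H^{s'}}^{1/4}\leq c_s''\,\ell^{-1/4}~.\]
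A bound of the same form holds for $W-\frac14$, and the corollary follows from \eqref{eq:curv}.\qed

\end{document}
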